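# Weighted Minimum Cut in Three Passes, and Not in Two

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how many passes over a stream of weighted edges are needed to compute an exact minimum cut in near-linear memory. The answer is three. For $n$-vertex graphs with polynomially bounded weights, we give a deterministic three-pass algorithm with $\tilde O(n)$ bits of memory and a deterministic two-pass algorithm with $\tilde O(n^{3/2})$ bits. We also prove that every randomized two-pass algorithm needs $\Omega(n^{3/2})$ bits. Since one pass is known to need $\Omega(n^2)$ bits, this fixes the space complexity, up to polylogarithmic factors, for every constant number of passes. Earlier algorithms with near-linear memory either (i) need a simple unweighted graph [Rubinstein, Schramm, Weinberg, ITCS'18; Assadi, Dudeja, SOSA'21] or (ii) make nearly logarithmically many passes [Mukhopadhyay, Nanongkai, STOC'20; Kenneth-Mordoch, Krauthgamer, ESA'25].

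Our two-pass algorithm adapts a degree argument from the distributed algorithm of [Daga, Henzinger, Nanongkai, Saranurak, STOC'19]. The latter uses large degrees in a simple graph to leave few places where a minimum cut can pass, and then evaluates pairs of such places along packed trees. We handle weighted graphs by showing that the candidates for a minimum cut form matrices that avoid a fixed permutation pattern.

## 1 Introduction

A minimum cut of a weighted graph $G=(V,E,w)$ is a set $\emptyset\ne S\subsetneq V$ that minimizes the weight of the edges leaving $S$. We write $\lambda$ for this weight. In the streaming model the edges arrive in an adversarial order, and an algorithm may read the sequence several times. The usual goal is a *semi-streaming* algorithm, one with $\tilde O(n)$ bits of memory, that makes as few passes as possible. Here $n=|V|$, and $\tilde O$ and $\tilde\Theta$ suppress polylogarithmic factors.

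One may ask for the value $\lambda$ or for a set $S$ attaining it. Our algorithms return both, and our lower bound applies to either objective alone.

One pass suffices for a $(1+\epsilon)$-approximation [AG09]; see [DGL+25, LNSW26] for the dependence on $\epsilon$. An exact answer in one pass needs $\Omega(n^2)$ bits [Zel11]. For simple unweighted graphs a second pass closes the gap. This follows from the work of Rubinstein, Schramm and Weinberg [RSW18], as observed in [ACK19], and Assadi and Dudeja [AD21] gave a simpler algorithm.

For weighted graphs, Mukhopadhyay and Nanongkai [MN20] gave a semi-streaming algorithm with $O(\log n)$ passes. The few-round cut-query algorithms of Kenneth-Mordoch and Krauthgamer [KK25] give $O(r)$ passes with $\tilde O(rn^{1+O(1/r)})$ memory, which is semi-streaming for $r=\Theta(\log n/\log\log n)$. Lee [Lee26] recently showed that a near-linear number of cut queries can certify the value of a weighted minimum cut. To our knowledge, it was not known whether any constant number of passes suffices, and two passes had not been ruled out. For comparison, the weighted minimum $s$-$t$ cut needs polynomially many passes [ACK19].

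**Our Contributions.** We settle both questions.

**Theorem 1.1.** *Consider streams that list the edges of an $n$-vertex graph with positive integer weights bounded by a polynomial in $n$.*

1. *A deterministic algorithm finds $\lambda$ and a minimum cut in three passes with $\tilde O(n)$ bits.*
2. *A deterministic algorithm finds $\lambda$ and a minimum cut in two passes with $\tilde O(n^{3/2})$ bits.*
3. *Every two-pass algorithm that outputs $\lambda$, or outputs a minimum cut, with probability at least $2/3$ uses $\Omega(n^{3/2})$ bits. This holds already for weights $O(n^{12})$.*

Thus weighted graphs need exactly one more pass than simple unweighted graphs. With randomization, the three-pass algorithm also works when weights can be increased and decreased (Theorem 5.3).

Our two-pass algorithm adapts a degree argument from the distributed edge connectivity algorithm of Daga, Henzinger, Nanongkai and Saranurak [DHNS19]. After sparsifying, they use a fact that goes back to Kawarabayashi and Thorup [KT19]: in a simple graph of minimum degree $\delta$, a set of far fewer than $\delta$ vertices sends most of its edges outside. Together with an expander decomposition, this leaves a sublinear number of places where a nontrivial minimum cut can pass. They then pack trees as in [Kar00] and evaluate exactly all cuts given by two tree edges. Our algorithms end with a similar step, and we will not need the expander decomposition. There are three obstacles.

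(i) A tree has $\Theta(n^2)$ pairs of edges, and we cannot afford a counter for each pair. Searching through the pairs adaptively is what costs [MN20] their $O(\log n)$ passes.

(ii) The degree argument fails for weighted graphs. In a heavy cycle with light chords, $\Theta(n^2)$ cuts are nearly minimum and no edge can be contracted.

(iii) The bound $n^{3/2}$ produced by the degree argument could be an artifact of the method.

For the first obstacle, we arrange the relevant pairs in matrices, called *blocks*, with $\tilde O(n)$ rows and columns in total. This step follows [MN20, GMW21]. Our main observation is that if six nearly minimum cuts occupy a certain permutation pattern in a block, then almost no weight can jump over the layers between them. In the situations we set up, this is impossible. The Marcus–Tardos theorem [MT04] then leaves only near-linearly many candidates, and one pass evaluates all of them.

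For the second obstacle, we store the $d$ heaviest edges at each vertex exactly and approximate only the other edges. Each endpoint of an unstored edge then has $d$ distinct neighbors along edges that are at least as heavy. This replaces the minimum degree, and it leaves $\tilde O(n^2/d)$ candidates. Taking $d=\sqrt n$ gives two passes. With one more pass we can learn each block exactly, apart from the edges between its rows and its columns. The same pattern is then forbidden with no assumption on degrees.

For the third obstacle, we construct a cycle in which one of $\sqrt n$ links on one side, and two of $\Theta(n)$ links on the other side, are slightly light. One pass with $o(n^{3/2})$ bits learns almost nothing about which links these are. The second pass therefore does not know which of $\Theta(n^{3/2})$ bits to keep.

## 2 Preliminaries

**Model.** The algorithm knows $V$. Each edge appears once in the stream, together with its weight, and the order is the same in every pass. Local computation is free as long as it fits in the memory bound. We use exhaustive search in two places, Fact 2.1 and Lemma 3.3, and do not try to optimize running time. In a *turnstile* stream, polynomially many updates add positive or negative amounts to the weights, and the final weights are nonnegative and polynomially bounded.

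**Notations.** For disjoint $A,B\subseteq V$, let $E(A,B)$ be the set of edges between them and $w(A,B)$ its weight. Let $\partial S=E(S,V\setminus S)$ and $C(S)=w(\partial S)$. A subscript indicates a graph other than $G$. We identify a cut with its complement when saying that a list contains it. For disjoint $A,B$,
$$C(A\cup B)=C(A)+C(B)-2w(A,B). \tag{1}$$
Throughout, $\epsilon=1/40$. A *sparsifier* of a graph $F$ is a graph $\tilde F$ on the same vertices with $|C_{\tilde F}(S)-C_F(S)|\le\epsilon\, C_F(S)$ for all $S$. A sparsifier reveals whether $G$ is connected, and if it is not, any component is a minimum cut. So we assume that $G$ is connected.

**Organization of this paper.** Algorithm 1 outlines both upper bounds. Section 3 constructs the blocks and Section 4 shows how to shortlist their entries. Section 5 gives the two algorithms, and Section 6 proves the lower bound.

> **Algorithm 1: Outline**
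> 1. In one pass, compute a sparsifier of $G$. In the two-pass version, store the heaviest edges at each vertex exactly.
> 2. Cover the minimum cuts by blocks and a short extra list (Section 3).
> 3. In the three-pass version only, spend a pass on better estimates for the blocks (Section 5.2).
> 4. Shortlist the entries with the smallest estimates (Section 4).
> 5. In one pass, evaluate all listed cuts exactly. Return the lightest.

**Previously known results.** We use the following facts.

**Fact 2.1.** *Let $F$ be a graph on $N$ vertices, $n\le N\le \mathrm{poly}(n)$, given by polynomially many insertions of polynomially bounded weights. A pair may be inserted repeatedly. One deterministic pass with $\tilde O(N)$ bits computes a sparsifier of $F$ (see [McG14]). For turnstile streams, one randomized pass with $\tilde O(N)$ bits does so with high probability [CKL22].*

The first statement is the standard merge-and-reduce method with $O(\log n)$ levels. Each reduction replaces a graph by one with $\tilde O(N)$ edges that preserves cuts within $1\pm\epsilon/\Theta(\log n)$. Such a graph exists by [BK96], and exhaustive search finds it within the memory bound.

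**Fact 2.2** ([NW61, Tut61, KS96]). *Let $H$ be connected with minimum cut weight $\lambda_H$. There is a distribution on spanning trees that contains each edge $e$ with probability at most $2w_H(e)/\lambda_H$. The number of cuts of weight at most $1.1\lambda_H$ is $n^{O(1)}$.*

**Fact 2.3** ([MT04]). *For every permutation matrix $\Pi$ there is a constant $c$ with the following property. A $p\times q$ zero-one matrix with more than $c(p+q)$ ones has a submatrix that has a one wherever $\Pi$ does.*

## 3 Covering the Minimum Cuts by Blocks

In this section we use a sparsifier to arrange the possible minimum cuts in matrices. The test that decides which tree edges are paired is the notion of *interest* from [MN20, GMW21]. We give a proof because we need the result in a particular form.

**Definition 3.1** (Block). A *block* consists of two chains $\emptyset\ne A_1\subsetneq\dots\subsetneq A_p$ and $\emptyset\ne B_1\subsetneq\dots\subsetneq B_q$ with $A_p\cap B_q=\emptyset$ and $A_p\cup B_q\ne V$. Its *entry* in row $i$ and column $j$ is the cut $S_{ij}=A_i\cup B_j$. Its *size* is $p+q$.

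**Theorem 3.2.** *Given a sparsifier $H$ of $G$, we can compute a list $\mathcal L_0$ of $O(n\log n)$ cuts and a family of blocks of total size $O(n\log^3 n)$, such that every minimum cut of $G$ is in $\mathcal L_0$ or is an entry of a block. The computation and its output take $\tilde O(n)$ bits in addition to $H$.*

Call $S$ *relevant* if $C_H(S)\le1.1\lambda_H$. Since $(1+\epsilon)/(1-\epsilon)<1.1$, every minimum cut of $G$ is relevant. The first step is Karger's tree packing argument [Kar00].

**Lemma 3.3.** *There are $O(\log n)$ spanning trees such that every relevant cut is crossed by at most two edges of one of them.*

*Proof.* A random tree from Fact 2.2 crosses a relevant cut at least once, and at most $2.2$ times in expectation. So it crosses three or more times with probability at most $0.6$. Take $O(\log n)$ independent trees and apply a union bound over the relevant cuts. ∎

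Such trees can be found by exhaustive search in $\tilde O(n)$ additional bits.

*Proof of Theorem 3.2.* Put in $\mathcal L_0$ every cut that is crossed exactly once by one of the trees. Now fix one tree $T$.

We decompose $T$ recursively. Given a subtree $T'$ with at least two edges, choose a centroid $z$ of $T'$. A *branch* consists of an edge of $T'$ at $z$ and the part of $T'$ beyond it. Recurse on each branch. The recursion has depth $O(\log n)$, and the subtrees at one depth are edge-disjoint. Any two edges of $T$ lie in different branches at some step.

Consider one step $(T',z)$. Root the whole tree $T$ at $z$, and let $e^\downarrow$ be the set of vertices below an edge $e$. Edges $e,f$ in different branches have disjoint sets $e^\downarrow,f^\downarrow$. Call them *partners* if
$$w_H(e^\downarrow,f^\downarrow)>\tfrac13\max\{C_H(e^\downarrow),C_H(f^\downarrow)\}.$$
An edge $e$ cannot have three partners $f$ with pairwise disjoint sets $f^\downarrow$, since together they would receive more than all the weight leaving $e^\downarrow$. Hence the partners of $e$ lie on two paths starting at $z$.

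By heavy path decomposition [ST83], partition the edges of $T'$ into downward paths so that every path from $z$ meets $O(\log n)$ of them. For each two of these paths $\pi,\pi'$ that contain a pair of partners, create a block. Its first chain consists of the sets $e^\downarrow$ for the edges $e\in\pi$ that have a partner in $\pi'$. Its second chain is defined symmetrically. The two chains are disjoint and avoid $z$, so this is a block.

Each edge of $T'$ occurs in $O(\log n)$ blocks of this step. Summing over the steps and the trees gives total size $O(n\log^3n)$. Each set in a chain is named by a tree, a root and an edge, so it takes $O(\log n)$ bits.

Finally, let $S$ be relevant and crossed by exactly two edges $e,f$ of $T$. At the step that separates $e$ from $f$, the cut is $e^\downarrow\cup f^\downarrow$ up to complement. By (1),
$$2w_H(e^\downarrow,f^\downarrow)\ge C_H(e^\downarrow)+\lambda_H-1.1\lambda_H\ge0.9\,C_H(e^\downarrow),$$
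and the same holds with $e$ and $f$ exchanged. So $e$ and $f$ are partners, and $S$ is an entry of a block. ∎

## 4 Shortlisting the Entries of a Block

Our algorithms will know the weight of each entry exactly, apart from one summand that they know approximately. This section gives a condition on that summand under which few entries need to be evaluated. The condition refers to the following pattern.

**Definition 4.1** (Frame). Let $\eta\ge0$. An *$\eta$-frame* in a block consists of rows $i_0<\dots<i_5$ and columns $j_0<\dots<j_5$ such that the six entries
$$S_{i_0j_5},\qquad S_{i_5j_0},\qquad S_r:=S_{i_rj_r}\quad(1\le r\le4)$$
all have weight at most $\lambda+\eta$. We call $S_3$ the *center* of the frame.

A *cell* is the submatrix of a block given by a set $\mathcal I$ of rows and a set $\mathcal J$ of columns. Let $Y$ assign a polynomially bounded nonnegative integer to each entry of a cell. We call $Y$ *tame* on the cell if, for every $\eta\ge0$, the center of every $\eta$-frame in the cell satisfies $Y(S_3)\le8\eta$.

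**Theorem 4.2.** *Let $Y$ be tame on a cell $\mathcal I\times\mathcal J$. Suppose that for each entry $S$ we can compute $C(S)-Y(S)$ exactly, and a number $\tilde Y(S)$ with $|\tilde Y(S)-Y(S)|\le\epsilon Y(S)$. Then we can select $O((|\mathcal I|+|\mathcal J|)\log n)$ entries that include a minimum cut of $G$ whenever the cell contains one.*

*Proof.* The *estimate* of $S$ is $C(S)-Y(S)+\tilde Y(S)$. Divide the entries into one class with $\tilde Y=0$ and $O(\log n)$ classes with $\tilde Y\in[t,2t)$, where $t$ is a power of two. The six positions of a frame form a permutation matrix. Let $c$ be its constant in Fact 2.3. From each class select the $\lceil c(|\mathcal I|+|\mathcal J|)\rceil$ entries with the smallest estimates, or the whole class if it is smaller.

Let the entry $S^*$ be a minimum cut. If $\tilde Y(S^*)=0$, then all estimates in its class are exact, so the first entry selected from that class is a minimum cut.

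Otherwise $S^*$ lies in the class of some $t$. Every entry of this class has
$$\frac{t}{1+\epsilon}\le Y\le\frac{2t}{1-\epsilon},$$
so its estimate is off by at most $2\epsilon t/(1-\epsilon)$. Let $\mathcal C$ be the set of entries of the class whose estimate is at most that of $S^*$. They all have weight at most $\lambda+\eta$, where $\eta=4\epsilon t/(1-\epsilon)$.

If $|\mathcal C|>c(|\mathcal I|+|\mathcal J|)$, then Fact 2.3 gives an $\eta$-frame made of entries of $\mathcal C$. Tameness then gives
$$\tfrac{40}{41}t\le Y(S_3)\le8\eta=\tfrac{32}{39}t,$$
which is false. So all of $\mathcal C$ is selected, including $S^*$. ∎

To prove tameness we need to know where the edges of a frame can go. For a frame, define
$$P=A_{i_5}\setminus A_{i_0},\qquad Q=B_{j_5}\setminus B_{j_0}.$$
For $r=1,2,3$, define the *layer* $L_r=S_{r+1}\setminus S_r$ and the set $F_r=E(S_r,V\setminus S_{r+1})$ of edges that *jump* over it. The next lemma is an uncrossing argument of the kind used for cactus and polygon representations [DKL76, Ben95].

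**Lemma 4.3.** *Every $\eta$-frame satisfies the following.*

1. *$w(P,Q)\le\eta$.*
2. *$w(F_r)\le2\eta$ for $r=1,2,3$.*
3. *$\partial S_3\subseteq F_2\cup F_3\cup E(L_2,L_3)$.*

*Proof.* Let $S=S_{i_0j_5}$ and $S'=S_{i_5j_0}$. Then $S\setminus S'=Q$ and $S'\setminus S=P$. Both $S\cap S'$ and $S\cup S'$ are nonempty proper subsets of $V$. Therefore
$$2\lambda+2\eta\ge C(S)+C(S')=C(S\cap S')+C(S\cup S')+2w(P,Q)\ge2\lambda+2w(P,Q),$$
which proves the first statement.

The layer $L_r$ is the union of the nonempty sets $P_r=A_{i_{r+1}}\setminus A_{i_r}\subseteq P$ and $Q_r=B_{j_{r+1}}\setminus B_{j_r}\subseteq Q$. Each of them is a cut of $G$ and so has weight at least $\lambda$. By (1) and the first statement, $C(L_r)\ge2\lambda-2\eta$. Hence
$$2\lambda+2\eta\ge C(S_r)+C(S_{r+1})=C(L_r)+2w(F_r)\ge2\lambda-2\eta+2w(F_r),$$
which proves the second statement.

An edge of $\partial S_3$ is in $F_2$ if its inner end is in $S_2$. It is in $F_3$ if its outer end is outside $S_4$. Otherwise it joins $L_2$ to $L_3$. ∎

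The sets $P_r$ and $Q_r$ need not be entries of the block. The proof uses that $\lambda$ is the minimum over *all* cuts, which is why the argument does not apply to $s$-$t$ cuts.

## 5 Min-Cut in Two and Three Passes

We now apply Theorem 4.2 twice, with different choices of $Y$.

### 5.1 Two Passes

**Theorem 5.1.** *A deterministic algorithm finds $\lambda$ and a minimum cut in two passes with $\tilde O(n^{3/2})$ bits.*

Let $d=\lceil\sqrt n\rceil$. In the first pass, each vertex keeps the $d$ heaviest incident edges seen so far, with ties broken by a fixed order. An edge that is kept by neither endpoint, on arrival or later, is handed to the algorithm of Fact 2.1.

This partitions $G$ into a graph $K$ with at most $nd$ edges, which we know exactly, and a graph $R$, for which we know a sparsifier $\tilde R$. The graph $H=K+\tilde R$ is a sparsifier of $G$, and we apply Theorem 3.2 to it.

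In each block, group the rows by the value of $\lfloor4|A_i|/d\rfloor$ and the columns by the value of $\lfloor4|B_j|/d\rfloor$. A group of rows and a group of columns form a cell. The next claim is the weighted form of the degree argument of [KT19, DHNS19].

**Claim 5.2.** *The function $Y=C_R$ is tame on each of these cells.*

*Proof.* Consider an $\eta$-frame in a cell. By the grouping, $|S_4\setminus S_1|<d/2$.

Let $v\in L_2$ be incident to an edge of $R$, and let $\theta$ be the largest weight of such an edge. Since $v$ did not keep this edge, $v$ has $d$ distinct neighbors in $G$ along edges of weight at least $\theta$. At least $d/2$ of them lie in $S_1$ or outside $S_4$. The edges from $v$ to these neighbors belong to $F_1\cup F_3$ and have total weight at least $\theta d/2$. On the other hand,
$$w_R(\{v\},L_3)\le\theta|L_3|\le\theta d/2.$$

We sum over $v\in L_2$. No edge is counted twice, because the neighbors used lie outside $L_2$. This gives $w_R(L_2,L_3)\le w(F_1)+w(F_3)\le4\eta$. By Lemma 4.3,
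$$C_R(S_3)\le w(F_2)+w(F_3)+w_R(L_2,L_3)\le8\eta.\qquad∎$$

*Proof of Theorem 5.1.* We know $C-Y=C_K$ exactly, and $\tilde Y=C_{\tilde R}$ approximates $Y$. So Theorem 4.2 applies to every cell.

Each row and each column of a block lies in $O(n/d)$ cells. The blocks have total size $\tilde O(n)$, so $\tilde O(n^2/d)$ entries are selected in all. Together with $\mathcal L_0$ they include a minimum cut. In the second pass we keep one counter for each listed cut, and we return the lightest. The memory used is $\tilde O(nd+n^2/d)=\tilde O(n^{3/2})$. ∎

### 5.2 Three Passes

**Theorem 5.3.** *A deterministic algorithm finds $\lambda$ and a minimum cut in three passes with $\tilde O(n)$ bits. For turnstile streams, a randomized algorithm does so with high probability within the same bounds.*

In the first pass we compute a sparsifier of $G$ and apply Theorem 3.2. Fix a block. Let $X(S_{ij})$ be the weight of the edges of $E(A_p,B_q)$ that cross $S_{ij}$. Every other edge crossing $S_{ij}$ is counted exactly once by
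$$a_i=w\big(A_i,\,V\setminus(A_i\cup B_q)\big)\qquad\text{or}\qquad b_j=w\big(B_j,\,V\setminus(B_j\cup A_p)\big).$$
Thus
$$C(S_{ij})=a_i+b_j+X(S_{ij}). \tag{2}$$

**Claim 5.4.** *The function $Y=X$ is tame on the whole block.*

*Proof.* In an $\eta$-frame, an edge of $E(A_p,B_q)$ that joins $L_2$ to $L_3$ has one end in $P$ and the other in $Q$. By Lemma 4.3,
$$X(S_3)\le w(F_2)+w(F_3)+w(P,Q)\le5\eta.\qquad∎$$

*Proof of Theorem 5.3.* In the second pass we compute all numbers $a_i$ and $b_j$ exactly. This takes $p+q$ counters per block.

In the same pass we approximate $X$. For each block, form an auxiliary bipartite graph with a vertex $\alpha_i$ for each set $A_i\setminus A_{i-1}$ and a vertex $\alpha'_j$ for each set $B_j\setminus B_{j-1}$, where $A_0=B_0=\emptyset$. An edge of $G$ between two such sets from different chains adds its weight to the corresponding pair $\alpha_i\alpha'_j$. Then $X(S_{ij})$ is the cut weight of $\{\alpha_1,\dots,\alpha_i,\alpha'_1,\dots,\alpha'_j\}$ in the auxiliary graph.

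The disjoint union of all auxiliary graphs has $\tilde O(n)$ vertices, and its edges can be generated as the stream is read. We compute one sparsifier of this union by Fact 2.1, adding isolated vertices if there are fewer than $n$.

By (2) and Claim 5.4, Theorem 4.2 now applies to each block as a single cell. It selects $\tilde O(n)$ entries in total. Together with $\mathcal L_0$ they include a minimum cut, and the third pass evaluates all of them.

The stream is accessed only through two sparsifiers and through counters that are linear in the weights. For turnstile streams we therefore use the second part of Fact 2.1, with independent randomness in the first two passes. ∎

## 6 Lower Bound for Two Passes

In this section we show that Theorem 5.1 is optimal up to polylogarithmic factors.

**Theorem 6.1.** *Every two-pass algorithm that outputs $\lambda$, or outputs a minimum cut, with probability at least $2/3$ uses $\Omega(n^{3/2})$ bits, even for weights $O(n^{12})$.*

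We first construct a random graph whose minimum cut reveals one bit of a matrix. We then show that the position of this bit is still hidden after the first pass. Hiding a pointer behind an intersection problem is also the approach of [ACK19], and our calculation uses the direct-sum method of [BJKS04].

### 6.1 The Hard Instances

We use the standard encoding of a matrix by its mixed differences. Let $z\in\{0,1\}^{a\times b}$, and extend it by zeros outside $[a]\times[b]$. The *gadget* $\Gamma(z)$ is the bipartite graph on $u_1,\dots,u_{a+1}$ and $v_1,\dots,v_{b+1}$ in which $u_iv_j$ has weight
$$2+z(i,j)-z(i-1,j)-z(i,j-1)+z(i-1,j-1)\in\{0,\dots,4\}.$$
Edges of weight zero are omitted. The *prefix* at position $(i,j)$ is $\{u_1,\dots,u_i,v_1,\dots,v_j\}$.

**Claim 6.2.** *The prefix at $(i,j)$ has cut weight $\kappa(i,j)-2z(i,j)$ in $\Gamma(z)$, where $\kappa(i,j)=2i(b+1)+2j(a+1)-4ij\ge0$.*

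*Proof.* The sums telescope. Each $u_i$ has weighted degree $2(b+1)$, each $v_j$ has weighted degree $2(a+1)$, and the edges inside the prefix have weight $2ij+z(i,j)$. ∎

**The random choices.** Let $k\ge2$ and $\ell=k^2$. The following are chosen independently and uniformly.

- *Data:* a $k\times3\ell$ zero-one matrix $x$ that is zero outside its first $\ell$ columns.
- *Selector strings:* $y_i\in\{0,1\}^\ell$ for $i\in[k]$, and $y'_{r,j}\in\{0,1\}^2$ for $r\in[\ell]$ and $j\in[3\ell]$.
- *Pointers:* $t_i\in[\ell]$ for $i\in[k]$, one index $r\in[\ell]$, and $t'_j\in[2]$ for $j\in[3\ell]$. We write $\tau$ for all of them.
- *Target:* $(i^*,j^*)\in[k]\times[\ell]$.

Put $j^\circ=2\ell+i^*-j^*$, so that $\ell<j^\circ\le3\ell$. Let $f_i=1$ exactly when $i=i^*$, and let $f'_j=1$ exactly when $j\in\{j^*,j^\circ\}$. The bits pointed at are
$$\beta_i=y_i(t_i),\qquad \beta'_j=y'_{r,j}(t'_j).$$
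The *guesses* are $c_i=\beta_i\oplus f_i$ and $c'_j=\beta'_j\oplus f'_j$. So exactly three guesses are wrong.

We write the selector strings into matrices.

- The matrix $z_i$ has size $k\times2k$. Its positions are identified with the pairs $(t,e)\in[\ell]\times\{0,1\}$, and it holds $y_i(t)\oplus e$ at $(t,e)$.
- The matrix $z'$ has size $\ell\times12\ell$. Its columns are the triples $(j,t,e)\in[3\ell]\times[2]\times\{0,1\}$ in lexicographic order. In any row $r_0$ and column $(j,t,e)$ it holds $y'_{r_0,j}(t)\oplus e$.

Let $\pi_j$ be the index of the column $(j,t'_j,c'_j)$. Then $\pi_1<\dots<\pi_{3\ell}$, the entry of $z_i$ at $(t_i,c_i)$ is $f_i$, and $z'(r,\pi_j)=f'_j$. Let $\kappa_i$ be the value of $\kappa$ for $z_i$ at position $(t_i,c_i)$, and let $\kappa'_j$ be its value for $z'$ at $(r,\pi_j)$. These depend only on the pointers and the guesses.

Finally, with $[\cdot]$ denoting an indicator, define
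$$\psi(j)=4j^2-8\ell j-2(k+1)j-[j>\ell].$$
Let $\nu(i,j)$ be $\psi(j)$ plus the cut weight of the prefix at $(i,j)$ in $\Gamma(x)$. By Claim 6.2,
$$\nu(i,j)=2i(3\ell+1)-4j(2\ell+i-j)-[j>\ell]-2x(i,j). \tag{3}$$
Fix an integer $N=O(k^4)$, $N\ge3$, that bounds all possible values of $\kappa_i$, $\kappa'_j$, $|\psi|$ and $|\nu|$. Put $\Lambda=N^6$.

**The stream.** It has three parts, in this order. All gadgets are vertex-disjoint.

1. The gadget $\Gamma(x)$.
2. The gadgets $\Gamma(z_i)$ with weights multiplied by $N^4$, and $\Gamma(z')$ with weights multiplied by $N^2$.
3. A cycle on new vertices, called *hubs*, and edges that attach every gadget vertex to a hub.

The cycle consists of two paths $\rho_0,\dots,\rho_k$ and $\gamma_0,\dots,\gamma_{3\ell}$ with $\rho_0=\gamma_0$ and $\rho_k=\gamma_{3\ell}$. The *row link* $\rho_{i-1}\rho_i$ has weight $\Lambda-N^4\kappa_i$. The *column link* $\gamma_{j-1}\gamma_j$ has weight $\Lambda-N^2\kappa'_j+\psi(j)$. All these weights are positive.

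Each attaching edge has weight $2\Lambda$. The attachments are as follows.

- In $\Gamma(x)$, attach $u_i$ to $\rho_{i-1}$ and $v_j$ to $\gamma_{j-1}$.
- In $\Gamma(z_i)$, attach the prefix at position $(t_i,c_i)$ to $\rho_{i-1}$, and the other vertices to $\rho_i$.
- In $\Gamma(z')$, attach $u_1,\dots,u_r$ to $\rho_0$, and the other vertices of that side to $\rho_k$. Attach $v_h$ to $\gamma_g$, where $g=|\{j:\pi_j<h\}|$.

The first part depends only on $x$, the second only on $(y,y')$, and the third only on $(\tau,c,c')$. The graph has $\Theta(k^2)$ vertices, no parallel edges, and weights $O(k^{24})$. Extra vertices attached to $\rho_0$ give any sufficiently large $n$, with $k=\Theta(\sqrt n)$.

Let $T_{ij}$ consist of $\rho_0,\dots,\rho_{i-1}$, $\gamma_0,\dots,\gamma_{j-1}$ and all vertices attached to them.

**Lemma 6.3.** *The unique minimum cut is $T_{i^*j^*}$ if $x(i^*,j^*)=1$, and $T_{i^*j^\circ}$ otherwise. Moreover, $\lambda+x(i^*,j^*)$ depends only on $k$ and the target.*

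*Proof.* By Claim 6.2, row link $i$ and the gadget $\Gamma(z_i)$ together contribute $\Lambda-2N^4f_i$ to any cut that crosses this link and no attaching edge. The set $T_{ij}$ meets $\Gamma(z')$ in the prefix at $(r,\pi_j)$, and it meets $\Gamma(x)$ in the prefix at $(i,j)$. Hence
$$C(T_{ij})=2\Lambda-2N^4f_i-2N^2f'_j+\nu(i,j). \tag{4}$$
Let $\Theta=2\Lambda-2N^4-N$. By (4), the cuts $T_{i^*j^*}$ and $T_{i^*j^\circ}$ have weight less than $\Theta$, and every other $T_{ij}$ has weight at least $\Theta$.

A cut that crosses an attaching edge has weight at least $2\Lambda$. Any other cut crosses a positive even number of links. If it is not one of the $T_{ij}$, there are three cases.

- It crosses two row links only. Its weight is at least $2\Lambda-2N^4$, because only one $f_i$ is nonzero.
- It crosses two column links only. Its weight is at least $2(\Lambda-N^3-N)$.
- It crosses at least four links. Its weight is at least $4(\Lambda-2N^4)$.

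All three bounds are at least $\Theta$.

It remains to compare the two light cuts. For $i=i^*$, the product $j(2\ell+i-j)$ equals $j^*j^\circ$ both at $j=j^*$ and at $j=j^\circ$. So by (3) and (4), their weights are $\mu-2x(i^*,j^*)$ and $\mu-1$, respectively, where $\mu$ depends only on $k$ and the target. The smaller one is $\mu-1-x(i^*,j^*)$. ∎

### 6.2 The Target Stays Hidden

We write $\mathbb I$ for mutual information in bits. We use the chain rule, and the fact that $\sum_p\mathbb I(Z_p;M)\le\mathbb I(Z_1,Z_2,\dots;M)$ for independent $Z_p$, also under conditioning. A subscript $-p$ denotes all coordinates other than $p$.

The next lemma says that a short message reveals little about one probed bit, even to someone who knows all the other probed bits.

**Lemma 6.4.** *Let $y_1,\dots,y_m$ be independent and uniform in $\{0,1\}^g$, where $g\ge2$, and let $M$ be any random variable. Let $t_1,\dots,t_m$ be uniform in $[g]$, independent of each other and of $(y,M)$. Put $\beta_p=y_p(t_p)$. Then*
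$$\sum_{p=1}^m\mathbb I(\beta_p;\,M,t,\beta_{-p})\le\frac{\mathbb I(y;M)}{g-1}.$$

*Proof.* Denote the $p$-th summand by $I_p$. Since $\beta_p$ is independent of $(t,\beta_{-p})$, we have $I_p=\mathbb I(\beta_p;M\mid t,\beta_{-p})$. Averaging over $t_p$, and using that the bits of $y_p$ are independent given $(t_{-p},\beta_{-p})$, we get
$$gI_p=\sum_{h=1}^g\mathbb I(y_p(h);M\mid t_{-p},\beta_{-p})\le\mathbb I(y_p;M\mid t_{-p},\beta_{-p}).$$
Conditioning also on the independent variable $t_p$ does not change the right side. By the chain rule it then equals $I_p+\mathbb I(y_p;M\mid t,\beta)$.

The strings $y_p$ are independent given $(t,\beta)$. Therefore
$$(g-1)\sum_pI_p\le\mathbb I(y;M\mid t,\beta)\le\mathbb I(y;M\mid t)=\mathbb I(y;M).$$
The second inequality holds because $\beta$ is a function of $(y,t)$. ∎

Consider a two-pass algorithm with $s$ bits of memory that succeeds with probability at least $2/3$. Fix its random bits so that it succeeds with probability at least $2/3$ on our distribution. Let $\sigma_1,\sigma_2,\sigma_3$ be its memory after the three parts in the first pass. Let $\sigma_4$ be its memory after the first part in the second pass.

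We compare the *real* experiment with a *null* experiment, in which all guesses are right: $c=\beta$ and $c'=\beta'$. The target is still drawn in the null experiment, but it is independent of everything else.

**Lemma 6.5.** *The distributions of $(x,\sigma_2,\tau,c,c',i^*,j^*)$ in the two experiments have total variation distance $O(\sqrt{s/k^3})$.*

*Proof.* The variable $U=(x,\sigma_2,\tau,\beta,\beta')$ is independent of the target and has the same distribution in both experiments. Let $\delta_i$ be the distance between $U$ and $U$ with the bit $\beta_i$ flipped. Define $\delta'_j$ in the same way for $\beta'_j$. Flipping a bit is a bijection, so the triangle inequality bounds the distance in the lemma by
$$\mathbb E\big[\delta_{i^*}+\delta'_{j^*}+\delta'_{j^\circ}\big].$$

Let $I_i$ be the mutual information between $\beta_i$ and the rest of $U$, and define $I'_j$ likewise. By Pinsker's inequality, replacing $\beta_i$ by a fresh uniform bit changes the distribution of $U$ by at most $\sqrt{I_i}$. The resulting distribution is invariant under the flip. Hence $\delta_i\le2\sqrt{I_i}$, and similarly $\delta'_j\le2\sqrt{I'_j}$.

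For the rows, apply Lemma 6.4 with $g=\ell$ and $M=(x,\sigma_2,r,t',\beta')$. Since $y$ is independent of $(x,r,t',\beta')$, we have $\mathbb I(y;M)\le s$. So $\sum_iI_i\le s/(\ell-1)$, and by concavity
$$\mathbb E\,\delta_{i^*}\le2\sqrt{s/(k(\ell-1))}.$$

For the columns, let $M'=(x,\sigma_2,t,\beta)$. As before, $\mathbb I(y';M')\le s$. Fix the value of $r$, which is independent of $(y',M')$, and apply Lemma 6.4 with $g=2$ to the strings $y'_r=(y'_{r,j})_j$. Averaging over $r$ gives
$$\sum_jI'_j\le\frac1\ell\sum_{r=1}^{\ell}\mathbb I(y'_r;M')\le\frac s\ell.$$
Each of $j^*$ and $j^\circ$ takes any given value with probability at most $1/\ell$. So $\mathbb E\,\delta'_{j^*}$ and $\mathbb E\,\delta'_{j^\circ}$ are at most $2\sqrt{s/\ell^2}$. The lemma follows from $\ell=k^2$. ∎

*Proof of Theorem 6.1.* Let $Z=(\sigma_1,\sigma_2,\sigma_4,\tau,c,c')$. This is a function of $(x,\sigma_2,\tau,c,c')$. Indeed, $\sigma_1$ is determined by $x$, the state $\sigma_3$ by $(\sigma_2,\tau,c,c')$, and $\sigma_4$ by $(\sigma_3,x)$.

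In the real experiment, condition on $Z$ and the target. The values of $\sigma_1$ and $\sigma_4$ then constrain only $x$. The values of $\sigma_2$ and of the guesses constrain only $(y,y')$. So $x$ and $(y,y')$ remain independent.

The output of the algorithm is a function of $Z$ and $(y,y')$. By Lemma 6.3, a correct output of either kind, together with the target, determines $x(i^*,j^*)$. Now sample $(y,y')$ afresh from its conditional distribution and finish the second pass. This gives a randomized rule that sees only $Z$ and the target, and predicts $x(i^*,j^*)$ with probability at least $2/3$. Let the rule answer arbitrarily on inputs that never occur in the real experiment.

In the null experiment, $x$ is independent of $(\tau,c,c')$, so $\mathbb I(x;Z)\le3s$. The target is uniform over the $k^3$ random bits of $x$ and is independent of $(x,Z)$. Hence the average of $\mathbb I(x(i,j);Z)$ over these bits is at most $3s/k^3$. By Pinsker's inequality and concavity, the rule succeeds in the null experiment with probability at most $1/2+\sqrt{3s/k^3}$.

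By Lemma 6.5,
$$\tfrac23\le\tfrac12+O\big(\sqrt{s/k^3}\big).$$
Therefore $s=\Omega(k^3)=\Omega(n^{3/2})$. ∎

## 7 Putting Everything Together

The three parts of Theorem 1.1 are Theorems 5.3, 5.1 and 6.1. For one pass, storing the graph matches the lower bound of [Zel11] up to a logarithmic factor. For any constant number of passes, deciding connectivity already takes $\Omega(n)$ bits [HRR98]. So the memory needed to compute $\lambda$ and a minimum cut is as follows, for deterministic and randomized algorithms alike.

| Passes | Memory in bits |
|---|---|
| 1 | $\tilde\Theta(n^2)$ |
| 2 | $\tilde\Theta(n^{3/2})$ |
| any constant $\ge3$ | $\tilde\Theta(n)$ |

Replacing each weighted edge by parallel edges shows that the two-pass lower bound also holds for unweighted multigraphs with polynomially many edges. The three-pass algorithm handles such streams, since Fact 2.1 allows repeated pairs. Thus the two-pass semi-streaming algorithms of [RSW18, AD21] cannot be extended from simple graphs to all multigraphs.

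## 8 Open Problems

Our two-pass algorithm sees the final weight of each edge when the edge arrives. Is $\tilde O(n^{3/2})$ memory enough for two passes over a turnstile stream?

Our lower bound uses large polynomial weights, while unit weights allow two passes with $\tilde O(n)$ bits. How does the two-pass complexity depend on the largest weight in between?

Finally, Lemma 4.3 concerns cuts given by two tree edges. An analogue for more tree edges might show that a minimum $k$-cut, for fixed $k$, can be found in a constant number of passes with near-linear memory.
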